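\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bb}{\mathbb}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\title{The deformational Hodge conjecture to finite order\\ and over transcendental fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\hrulefill
\begin{abstract}
Let $X$ be smooth and projective over $A=K[[t_1,\dots,t_m]]$, where $K$ is any field of characteristic zero. For every complete intersection $A/I$, we determine which algebraic cohomology classes of the special fibre lift formally to the $K$-theory of $X\otimes_AA/I$. It suffices that the special fibre be defined over a number field or satisfy the Lefschetz standard conjecture. At finite order the criterion is strictly stronger than the Hodge condition. We also show that dropping all hypotheses would settle an open case of the standard conjectures.

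\begin{center}{\bf R\'esum\'e}\end{center}
{\bf La conjecture de Hodge déformationnelle à l'ordre fini et sur les corps transcendants.} Nous donnons un critère exact de relèvement en $K$-théorie au-dessus d'une intersection complète, sur un corps quelconque de caractéristique nulle, sous une hypothèse portant sur la seule fibre spéciale.
\end{abstract}
\noindent\hrulefill

\section*{Version fran\c{c}aise abr\'eg\'ee}
Soit $X$ projectif et lisse sur $A$. Supposons que sa fibre spéciale $Y$ provienne d'un corps de nombres ou vérifie la conjecture standard de Lefschetz. Soit $I\subset A$ engendré par une suite régulière. Une classe algébrique de degré $2p$ sur $Y$ provient alors, à un multiple près, de la $K$-théorie continue de $X\otimes_AA/I$ exactement lorsque son prolongement horizontal appartient à $\sum_jI^jF^{p-j}$ (théorème \ref{main}). Le théorème de Goodwillie fournit une obstruction, que le théorème de Lefschetz difficile ramène à son terme principal. Les théorèmes \ref{compare} et \ref{limits} comparent ce critère à la condition de Hodge et précisent le rôle des hypothèses.

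\section{Introduction and statement of the main results}
The deformational part of Grothendieck's variational Hodge conjecture, singled out by S.~Bloch, H.~Esnault, and M.~Kerz \cite{BEK1,BEK2}, asks that a cycle class which stays in the Hodge filtration should lift to the $K$-theory of all thickenings of the special fibre. For smooth schemes over $K[[t]]$ there are two general results. M.~Morrow \cite[Thm.~1.1]{Mo} treated proper schemes when $K$ is algebraic over $\bb Q$; see also \cite{GG}, and \cite{BLMP} for a semistable variant. Bloch, Esnault, and Kerz \cite[Thm.~1.2]{BEK2} treated projective schemes over any $K$ of characteristic zero, provided that the \emph{generic} fibre has Chow--K\"unneth projectors in even degrees. This note extends these results in two directions. A hypothesis on the \emph{special} fibre turns out to suffice. Moreover, we obtain an exact criterion for lifting over any complete intersection in the base, and in particular to any finite order.

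Let $K$ be a field of characteristic zero, let $A=K[[t_1,\dots,t_m]]$ with maximal ideal $\m$, and let $X$ be proper and smooth over $A$, of relative dimension $d$, with special fibre $Y$. Write $H^n=H^n_\dR(X/A)$. Each $x\in H^n_\dR(Y/K)$ has a unique lift $\widetilde x\in H^n$ which is flat for the Gauss--Manin connection. For an ideal $I\subseteq\m$ put $X_I=X\otimes_AA/I$ and
\[\widehat K_0(X_I)=\varprojlim_rK_0(X_{I+\m^r}),\qquad F^p_IH^n=F^pH^n+I\,F^{p-1}H^n+I^2F^{p-2}H^n+\cdots.\]
Call $z,z'\in K_0(Y)$ \emph{proportional} if $\ch(z')=N\ch(z)$ in $H^*_\dR(Y/K)$ for some integer $N\ge1$.

\begin{theorem}\label{main}
Suppose that $X$ is projective and that one of the following holds:
\begin{enumerate}
\item[(a)] $Y$ is defined over a subfield of $K$ which is algebraic over $\bb Q$;
\item[(b)] $Y$ satisfies the Lefschetz standard conjecture;
\item[(c)] the even K\"unneth projectors of the generic fibre of $X$ are algebraic.
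\end{enumerate}
Then for every $z\in K_0(Y)$ there is a proportional class $z'$ such that, for every ideal $I\subseteq\m$ generated by a (possibly empty) regular sequence, the following are equivalent:
\begin{enumerate}
\item[(i)] $z'$ lifts to $\widehat K_0(X_I)$;
\item[(ii)] $\widetilde{\ch_p(z)}\in F^p_IH^{2p}$ for all $p$.
\end{enumerate}
In case (a), if $z$ is also defined over the subfield, one may take $z'=z$. If $K$ itself is algebraic over $\bb Q$ and $m=1$, then $X$ need only be proper.
\end{theorem}

For $m=1$ and $I=0$, the last sentence is Morrow's theorem, and case (c) gives that of Bloch, Esnault, and Kerz. Cases (a) and (b) place no condition on $K$ or on the projective deformation. For example, (b) covers every projective deformation of a smooth ample complete intersection in a product of curves, surfaces, and abelian varieties.

One might have expected, in place of (ii), the weaker condition that $z$ be \emph{Hodge modulo $I$}, meaning $\widetilde{\ch_p(z)}\in F^pH^{2p}+IH^{2p}$ for all $p$. The two compare as follows.

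\begin{theorem}\label{compare}
\begin{enumerate}
\item[(1)] If $A/I$ is a reduced complete intersection, then (ii) holds if and only if $z$ is Hodge modulo $I$.
\item[(2)] If $m=1$ and $z$ is Hodge modulo $t^n$, with $n\ge\lfloor d/2\rfloor(r-1)+1$, then (ii) holds for $I=(t^r)$.
\item[(3)] For every $n\ge2$ there are a smooth hypersurface $X$ over $\overline{\bb Q}[[t]]$ and a class $z$, Hodge modulo $t^n$, such that no class proportional to $z$ lifts even to $K_0(X_{(t^2)})$.
\item[(4)] For the radical ideal $I=(t_1t_2,t_1t_3,t_2t_3)$, there are a smooth sextic fourfold $X$ over $\overline{\bb Q}[[t_1,t_2,t_3]]$ and a class $z$, Hodge modulo $I$, such that no class proportional to $z$ lifts to $\widehat K_0(X_I)$.
\end{enumerate}
\end{theorem}

The ideal statement would be Theorem \ref{main} with none of (a)--(c) assumed. We do not prove this. It follows from the Lefschetz standard conjecture by (b), and we show that it implies a weak form of that conjecture which, to our knowledge, is open already for $H^2$ of fourfolds. We also show that the passage from $z$ to $z'$ cannot be avoided, confirming the doubt expressed in \cite[Rmk.~1.3]{BEK2}.

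\begin{theorem}\label{limits}
\begin{enumerate}
\item[(1)] If $K$ is not algebraic over $\bb Q$, there are an abelian threefold $X$ over $K[[t]]$ and a class $z$ with $\ch(z)=0$ which does not lift to $K_0(X_{(t^2)})$.
\item[(2)] Suppose that the conclusion of Theorem \ref{main} holds, with $I=0$, for every smooth projective $X$ over $\bb C[[t]]$. Then, for every smooth complex projective variety $M$ and smooth hyperplane section $Z$, the inverse of the isomorphism $H^q(M,\bb Q)\to H^q(Z,\bb Q)$, $q<\dim Z$, is induced by an algebraic cycle.
\end{enumerate}
\end{theorem}

As in \cite{Mo,BEK2} and in J.~Pridham's work on semiregularity \cite{Pr}, the starting point is Goodwillie's theorem. The obstruction complex that it yields is the characteristic zero counterpart of the one found by X.~Hu over truncated Witt vectors \cite{Hu}. The main step is Proposition \ref{key}, which reduces the obstruction to its leading term. It adapts P.~Deligne's construction of a canonical splitting of the Leray filtration \cite{De2}.

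\section{The obstruction complex}
Differential forms are taken over $\bb Q$ unless a base is indicated. For an ideal $J\subseteq A$, let $F^p_J\subseteq\Omega^\bullet_X$ be the subcomplex whose term in degree $a$ is $J^{p-a}\Omega_X^a$, non-positive powers of $J$ being $A$. Define $F^p_J\Omega^\bullet_{X/A}$ in the same way.

\begin{lemma}\label{rel}
The map $\bb H^n(X,F^p_J\Omega^\bullet_{X/A})\to H^n$ is injective, with image $F^p_JH^n$.
\end{lemma}
\begin{proof}
The modules $H^b(X,\Omega^a_{X/A})$ are free and the Hodge-to-de-Rham spectral sequence degenerates \cite[Thm.~5.5]{De1}. The analogous spectral sequence for $F_J^p\Omega^\bullet_{X/A}$ has $E_1$-terms $J^{p-a}H^b(X,\Omega^a_{X/A})$. It embeds in the former one, so it degenerates too. The map is therefore injective, and its source has graded pieces $J^{p-a}\gr^a_FH^n$. The image contains each $J^jF^{p-j}H^n$, and so equals $F^p_JH^n$.
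\end{proof}

The Leray filtration $G^j=\Omega^j_A\wedge\Omega_X^{\bullet-j}$ is locally split in each degree, and $\Omega^j_A$ is flat over $A$ by N\'eron--Popescu desingularisation. Hence $\gr^j_GF^p_J=\Omega^j_A\otimes_AF_J^{p-j}\Omega^\bullet_{X/A}[-j]$. We also write $G$ for the filtration $\Omega^j_K\wedge\Omega_Y^{\bullet-j}$ of $\Omega_Y^\bullet$, and for the filtrations induced on cohomology. Put
\[\cH^p=\bb H^{2p}(Y,\Omega_Y^{\ge p}).\]
This group receives the absolute cycle class map from $CH^p(Y)_{\bb Q}$ and the absolute Chern character $\ch_p^{\rm abs}$. Its graded piece $\gr^j_G\cH^p$ is a subquotient of $\Omega^j_K\otimes_KF^{p-j}H_\dR^{2p-j}(Y/K)$, and $G^1\cH^p$ is the kernel of the map to $H^{2p}_\dR(Y/K)$. For $x\in\cH^p$, let $\widetilde x$ be the flat lift of its image under this map.

Now fix $I$ as in Theorem \ref{main}. Extend a regular sequence generating $I$ to a system of parameters, by elements $g_1,\dots,g_e$, and put $J_r=I+(g_1^r,\dots,g_e^r)$. These ideals are $\m$-primary, generated by regular sequences, and cofinal with the $I+\m^r$. Define
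\[D^p=R\varprojlim_\nu R\Gamma(Y,F^p_\m/F^\nu_\m),\qquad C^p=R\varprojlim_rR\Gamma(Y,F^p_\m/F^p_{J_r}).\]
If $\m^c\subseteq J\subseteq\m$, then
\begin{equation}F^{c\nu}_\m\subseteq F^\nu_J\subseteq F_\m^\nu,\label{cofinal}\end{equation}
so there is a natural map $D^p\to C^p$. We have $G^pC^p=0$. By Lemma \ref{rel} the spectral sequence of $G$ reads
\begin{equation}E_1^{j,n}(C^p)=\varprojlim_r\ \Omega^j_A\otimes_A\big(F_\m^{p-j}H^n/F_{J_r}^{p-j}H^n\big)\Longrightarrow H^{j+n}(C^p);\label{ss}\end{equation}
no $\varprojlim^1$ appears because the transition maps are surjective. In particular $E_1^{0,n}(C^p)=F^p_\m H^n/F^p_IH^n$. Similarly $E_1^{0,n}(D^p)=F^p_\m H^n$. In both cases $d_1$ is induced by the absolute Gauss--Manin connection.

\begin{lemma}\label{lead}
The projection $D^p\to R\Gamma(Y,\Omega_Y^{\ge p})$ is a quasi-isomorphism. The resulting map
\[o:\cH^p\longrightarrow H^{2p}(C^p)\]
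preserves $G$, and $o(x)\in G^1$ if and only if $\widetilde x\in F^p_IH^{2p}$.
\end{lemma}
\begin{proof}
Filter $F^p_\m/F^\nu_\m$ by $F_\m$ and by $G'^j=\Omega^j_K\wedge\Omega_X^{\bullet-j}\subseteq G^j$. On $\gr^j_{G'}\gr^{q+j}_{F_\m}$ the projection is, up to a shift, the tensor product of $\Omega^j_K$ with the Koszul resolution
\[\big(\m^q/\m^{q+1}\otimes_K\cO_Y\to\m^{q-1}/\m^q\otimes_K\Omega^1_{X/K}|_Y\to\cdots\to\Omega^q_{X/K}|_Y\big)\longrightarrow\Omega^q_{Y/K}[-q].\]
So the projection is a filtered quasi-isomorphism from $G'$ to $G$. This proves the first two claims. The image of $x$ in $E_1^{0,2p}(D^p)\subseteq H^{2p}$ is killed by $d_1$ and lifts the de Rham class of $x$, so it is $\widetilde x$. Thus $o(x)$ has image $\widetilde x$ in $\gr^0_GH^{2p}(C^p)\subseteq F^p_\m H^{2p}/F^p_IH^{2p}$.
\end{proof}

\begin{proposition}\label{good}
Let $z\in K_0(Y)$. If $o(\ch^{\rm abs}_p(z))=0$ for all $p$, then $z$ lifts to $\widehat K_0(X_I)$. If $z$ lifts to $\widehat K_0(X_I)$, then it satisfies (ii).
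\end{proposition}
\begin{proof}
Let $J$ be $\m$-primary and generated by a regular sequence, and let $HN$ denote negative cyclic homology over $\bb Q$. We use two known results. The first is Goodwillie's theorem \cite{Go,CW}, combined with Zariski descent \cite{TT}: the Chern character identifies the cofibre of $K(X_J)\to K(Y)$ with that of $HN(X_J)\to HN(Y)$. The second is the Feigin--Tsygan formula \cite{FT}, natural in the pair $(X,J)$:
\[HN(X_J)\simeq\prod_pR\varprojlim_\nu R\Gamma(Y,F^p_J/F^\nu_J)[2p].\]
In detail, $HN$ of a $\bb Q$-scheme is the product of the shifted steps of the Hodge filtration on its Hodge-completed derived de Rham cohomology \cite{Lo,An}, and for a complete intersection this filtration is $F_J$ by \cite[VIII.2.2]{Il}. The latter comparison is checked on graded pieces. It uses only that the cotangent complex of $X_J$ is the two-term conormal complex, with flat terms, so it applies inside the regular scheme $X$. For $J=\m$ the formula becomes $HN_0(Y)=\prod_p\cH^p$, and the Chern character has components $\ch_p^{\rm abs}$ \cite{We}. (For projective $Y$, naturality reduces this last point to products of Grassmannians over $\bb Q$.)

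By (\ref{cofinal}), the cofibre of $K(X_J)\to K(Y)$ is therefore $\prod_pR\Gamma(Y,F^p_\m/F^p_J)[2p]$. Taking the homotopy limit over the $J_r$ gives an exact sequence
\[\pi_0\operatorname{holim}_rK(X_{J_r})\longrightarrow K_0(Y)\xrightarrow{\ o\circ\ch^{\rm abs}\ }\prod_pH^{2p}(C^p),\]
whence the first claim. If $z$ lifts, apply this sequence and Lemma \ref{lead} with $I$ replaced by $J_r$. We find $\widetilde{\ch_p(z)}\in\bigcap_rF^p_{J_r}H^{2p}=F^p_IH^{2p}$.
\end{proof}

\section{Reduction to the leading term: proof of Theorem \ref{main}}
Proposition \ref{good} gives (i)$\Rightarrow$(ii) for any $z'$ proportional to $z$. Conversely, (ii) puts the obstruction in $G^1$, and we must choose $z'$ so that it vanishes.

Suppose first that $K$ is algebraic over $\bb Q$ and $m=1$, with $X$ proper. The spectral sequences of $D^p$ and $C^p$ then have only the columns $j=0,1$. For all $n$, the map $H^n(D^p)=F^pH^n_\dR(Y/K)\to E_1^{0,n}(D^p)$ is the flat lift, so it is injective. Hence $d_1$ is surjective on $E_1(D^p)$, and so also on its quotient $E_1(C^p)$. Thus $G^1H^{2p}(C^p)=0$, and $z'=z$ works.

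From now on $X$ is projective. Let $\ell\in\bb H^2(X,\Omega_X^{\ge1})$ be the class of an ample line bundle. Cup product with $\ell$ gives maps $\cH^p\to\cH^{p+1}$ and $C^p\to C^{p+1}[2]$, which preserve $G$ and commute with $o$.

\begin{lemma}\label{HL}
For $n\le d$ and all $j,p$, the map $\ell^{d-n}:\gr^j_GH^{j+n}(C^p)\to\gr_G^jH^{j+2d-n}(C^{p+d-n})$ is bijective.
\end{lemma}
\begin{proof}
By hard Lefschetz on $Y$ and Nakayama's lemma, $\ell^{d-n}$ maps $F^qH^n$ isomorphically to $F^{q+d-n}H^{2d-n}$ for every $q\in\bb Z$. The same then holds for each filtration $F_J$. So $\ell^{d-n}:E_1^{j,n}(C^p)\to E_1^{j,2d-n}(C^{p+d-n})$ is bijective by (\ref{ss}). As $d_1$ preserves $n$, it is also bijective on $E_2$.

Deligne's argument \cite{De1} now shows that $E_2=E_\infty$, for all $p$ at once. Suppose $E_2=E_s$ with $s\ge2$, and let $y\in E_s^{j,n}$ satisfy $\ell^{d-n+1}y=0$. Then $d_sy\in E_s^{j+s,n-s+1}$ is killed by $\ell^{d-n+1}$, which is injective on that group. So $d_sy=0$. Such elements $y$ generate $E_s$ under $\ell$, whence $d_s=0$.
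\end{proof}

Call $x\in\cH^q$, with $2q\le d$, \emph{strongly primitive} if
\begin{equation}\ell^{\,d-2q+s}x\in G^{s+1}\qquad\text{for all }s\ge1.\label{sp}\end{equation}
The case $s=1$ shows that its de Rham class is primitive. Call $x\in\cH^p$ \emph{split} if $x=\sum_q\ell^{p-q}x_q$, with $q\le\min(p,d-p)$ and each $x_q\in\cH^q$ strongly primitive. These notions involve only $Y$ and its polarisation.

\begin{proposition}\label{key}
If $x\in\cH^p$ is split and $\widetilde x\in F^p_IH^{2p}$, then $o(x)=0$.
\end{proposition}
\begin{proof}
The Lefschetz decomposition of $H^{2p}$ is horizontal and compatible with $F$, hence with $F_I$. So $\widetilde x_q\in F^q_IH^{2q}$, and $o(x_q)\in G^1$ by Lemma \ref{lead}. Suppose that $o(x_q)\in G^s$ for some $s\ge1$, and put $n=2q-s$. By (\ref{sp}),
\[\ell^{d-n}o(x_q)=o(\ell^{\,d-2q+s}x_q)\in G^{s+1}.\]
Lemma \ref{HL} gives $o(x_q)\in G^{s+1}$. The filtration is finite, so $o(x_q)=0$ for each $q$.
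\end{proof}

\subsubsection*{Case (a)}
Write $Y=Y_0\otimes_kK$, where $k$ is the algebraic closure of $\bb Q$ in $K$. Spread $z$ out over $Y_0\times_kT$, with $T$ smooth and geometrically connected. Its Chern character is a flat section of the constant bundle $H^*_\dR(Y_0/k)\otimes\cO_T$, so it is constant. Specialising at a closed point of $T$ and pushing forward to $Y_0$ gives a proportional class $z'$ defined over $k$. If $z$ is already defined over $k$, take $z'=z$.

In the same way, a power of an ample line bundle on $X$ restricts on $Y$ to a bundle from $Y_0$, up to an element of $\operatorname{Pic}^0(Y)$. That element lifts to $X$, since $\operatorname{Pic}^0_{X/A}$ is smooth in characteristic zero. So we may assume that $\ell|_Y$ comes from $Y_0$. Now $\ch_p^{\rm abs}(z')$ comes from $\bb H^{2p}(Y_0,\Omega_{Y_0}^{\ge p})=F^pH^{2p}_\dR(Y_0/k)$. The Lefschetz decomposition of this group writes it as $\sum\ell^{p-q}x_q$ with $\ell^{d-2q+1}x_q=0$. It is therefore split, and Propositions \ref{key} and \ref{good} finish the proof.

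\subsubsection*{Correspondences}
For cases (b) and (c), recall that $\ch:K_0(Y)_{\bb Q}\to CH^*(Y)_{\bb Q}$ is bijective. After clearing denominators, it is enough to prove the following: \emph{each algebraic class $x\in\cH^p$ is congruent modulo $G^1$ to an algebraic class $x'$, independent of $I$, such that $\widetilde x\in F_I^pH^{2p}$ implies $o(x')=0$.}

Let $f:X\times_AX\to X$ be the second projection. Integration along its fibres is the composite
\[Rf_*\Omega^\bullet_{X\times_AX}\to(R^df_*\Omega^\bullet_{X\times_AX})[-d]\to\Omega_X^\bullet[-2d].\]
Here $R^df_*$ is applied termwise, and the second map comes from $\Omega^a_{X\times_AX}\to f^*\Omega_X^{a-d}\otimes\Omega^d_f$ and the coherent trace. It is $\Omega_X^\bullet$-linear, so it preserves $G$ and sends $F_J^{p+d}$ to $F^p_J$. A class in $\bb H^{2c}(X\times_AX,\Omega^{\ge c})$ therefore acts as a correspondence on the complexes $D^p$ and $C^p$, with the usual shifts. The action preserves $G$, commutes with $o$, and is given on $E_1$-terms by the usual action on $H^*$. Taking $A=K$, cycles on $Y\times Y$ act in this way on $\bigoplus_p\cH^p$, compatibly with their action on Chow groups \cite[\S4]{BEK2}.

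\subsubsection*{Case (b)}
For each $0\le n\le d$ there is a cycle $\Lambda_n\in CH^n(Y\times Y)_{\bb Q}$ inducing the inverse of $\ell^{d-n}:H^n_\dR(Y/K)\to H_\dR^{2d-n}(Y/K)$, and the Lefschetz components of algebraic de Rham classes are algebraic \cite{Kl}. By Proposition \ref{key}, it suffices to take an algebraic $x\in\cH^q$ with primitive de Rham class, and to make it strongly primitive by subtracting algebraic classes in $G^1$.

Suppose that (\ref{sp}) holds for all indices smaller than $s$. Put $n=2q-s$. Then $\ell^{d-n}x\in G^s$: this is primitivity if $s=1$, and follows from (\ref{sp}) for $s-1$ otherwise. The relevant piece $\gr^s_G$ is a subquotient of $\Omega^s_K\otimes H_\dR^{2d-n}(Y/K)$. If $n<0$ it vanishes, and (\ref{sp}) holds for $s$. If $n\ge0$, then $\ell^{d-n}\Lambda_n$ acts on it as the identity, so
\[x-\Lambda_n\ell^{d-n}x\]
satisfies (\ref{sp}) for $s$. The correction is algebraic and lies in $G^s$, so the earlier conditions persist. After $2q$ steps the class is strongly primitive. Note that the cycles $\Lambda_n$ are never required to deform.

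\subsubsection*{Case (c)}
Here we use the projector argument of \cite{BEK2}. As $X\times_AX$ is regular, there is $\Pi\in K_0(X\times_AX)_{\bb Q}$ such that $\pi=\ch_d^{\rm abs}(\Pi)$ induces the $2p$-th K\"unneth projector on the generic fibre, and hence on the free module $H^*$. Put $x'=\pi^px$, which is algebraic and congruent to $x$ modulo $G^1$. For $j\ge1$, $\pi$ kills $E_1^{j,2p-j}(C^p)$, so it maps $G^jH^{2p}(C^p)$ into $G^{j+1}$. If $\widetilde x\in F^p_IH^{2p}$, then $o(x)\in G^1$ and $o(x')=\pi^po(x)=0$. This completes the proof of Theorem \ref{main}.

\section{Comparison with the Hodge condition: proof of Theorem \ref{compare}}
Let $\xi\in F^pH^{2p}_\dR(Y/K)$. For $j\ge1$, let $\fa_j\subseteq A$ be the ideal generated by the coordinates of $\widetilde\xi$ in the free module $H^{2p}/F^{p-j+1}$. These ideals decrease, and vanish for $j>\min(p,d-p)$. The Hodge condition modulo $I$ says that $\fa_1\subseteq I$, whereas
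\[\widetilde\xi\in F^p_IH^{2p}\iff\fa_j\subseteq I^j\ \text{ for all }j\ge1.\]

Write $\widetilde\xi=u+\sum f_\mu e_\mu$, where $u\in F^{p-j+1}$ and the $e_\mu$ form a basis of a complement. Let $j\ge2$, so that $u\in F^{p-j+2}+\fa_{j-1}F^{p-j+1}$. By Griffiths transversality, $\nabla_{\partial/\partial t_i}$ induces an $A$-linear map $F^{p-j+1}\to H^{2p}/F^{p-j+1}$ which kills $F^{p-j+2}$. The equation $\nabla\widetilde\xi=0$ thus gives $\partial f_\mu/\partial t_i\in\fa_{j-1}$, and so
\begin{equation}\partial\fa_j/\partial t_i\subseteq\fa_{j-1}\qquad(j\ge2).\label{der}\end{equation}

\begin{proof}[Proof of (1)]
Let $I=(g_1,\dots,g_c)$ with the $g_k$ a regular sequence, and suppose inductively that $\fa_{j-1}\subseteq I^{j-1}$. Write $f\in\fa_j$ as $P(g_1,\dots,g_c)$, with $P$ a form of degree $j-1$ over $A$. Since $\gr_IA$ is a polynomial ring over $A/I$, (\ref{der}) gives $\sum_k(\partial g_k/\partial t_i)\,\partial_kP\equiv0$ modulo $I$ for all $i$. As $A/I$ is reduced, the matrix $(\partial g_k/\partial t_i)$ has rank $c$ at each of its generic points, by the Jacobian criterion. So all $\partial_kP$ vanish modulo $I$. Hence so does $P$, and $f\in I^j$.
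\end{proof}

\begin{proof}[Proof of (2)]
If $\fa_1\subseteq(t^n)$, then (\ref{der}) gives $\fa_j\subseteq(t^{n+j-1})$. The hypothesis on $n$ ensures that $n+j-1\ge jr$ for $1\le j\le d/2$.
\end{proof}

The examples are deformations of the Fermat variety $Y\subset\bb P^{2p+1}$ with equation $f_0=\sum x_i^q$. Similar period computations are used in \cite{MV} to study Hodge loci. For a tuple $b$ of positive integers with $\sum b_i=eq$, put
\[\omega_b(f)=\Res\Big(\prod x_i^{b_i-1}\,\Omega/f^e\Big),\]
where $\Omega$ is the standard volume form on projective space. We recall three facts.

First, for $j\ge1$ the $\omega_b(f)$ with $e\le p+1-j$ generate $F^{p+j}H^{2p}$ of the smooth hypersurface $f=0$, by Griffiths' theory \cite[Ch.~6]{Vo1}. Second, the primitive cohomology of $Y$ is a sum of eigenlines $V(a)$ for $\mu_q^{2p+2}$, indexed by tuples $a$ of non-zero residues modulo $q$ with sum zero. The line $V(a)$ is spanned by $\omega_b(f_0)$ for any $b\equiv a$, as reducing the pole order only introduces non-zero factors. Third, suppose that the indices are grouped in pairs $\{i,i'\}$ with $a_i+a_{i'}=0$. Then $V(a)$ lies in the span of the classes of the linear spaces $\{x_i=\epsilon_ix_{i'}\}$, $\epsilon_i^q=-1$, attached to that pairing \cite{Ra,Sh}.

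For such an $a$, let $\xi$ be a non-zero rational class in $\sum_uV(ua)$, where $u$ runs over $(\bb Z/q)^\times$. It is a rational combination of those linear spaces, so a multiple of it is $\ch(z)$ for some $z\in K_0(Y)$. Its components are Galois conjugate, hence all non-zero. Thus
\begin{equation}\langle\xi,\omega_b(f_0)\rangle\ne0\iff b\equiv ua\text{ for some unit }u.\label{supp}\end{equation}
For the family $f=f_0-tg$, duality shows that $\fa_j$ is generated by the series
\begin{equation}\langle\widetilde\xi,\omega_b(f)\rangle=\sum_{k\ge0}\binom{e+k-1}{k}t^k\Big\langle\xi,\Res\Big(g^k\prod x_i^{b_i-1}\,\Omega/f_0^{e+k}\Big)\Big\rangle,\qquad e\le p+1-j.\label{period}\end{equation}

\begin{proof}[Proof of (3)]
Choose $R\ge2n$ so large that $q=R!$ satisfies $q\ge(n-1)\varphi(q)$, where $\varphi$ is Euler's function. Take $2p+2=q$ and $g=x_0\cdots x_{q-1}$. Let $a$ contain each unit modulo $q$ exactly $n-1$ times, its other entries being $q/2$. The entries can be paired as above, and each $ua$ is a permutation of $a$.

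Represent the entries in $[1,q-1]$, so that their sum is $q(p+1)$. For $1\le k\le R$, exactly $n-1$ of them are at most $k$, namely those equal to $1$. So the least $e$ for which some $b$ satisfies $b+(k,\dots,k)\equiv ua$ is $p+n-k$. For $k=0$ it is $p+1$. By (\ref{supp}) and (\ref{period}),
\[\fa_j=(t^{n+j-1})\qquad\text{whenever }n+j-1\le R.\]
In particular $\fa_1=(t^n)$, while $\fa_n=(t^{2n-1})\not\subseteq(t^2)^n$. Proposition \ref{good} concludes.
\end{proof}

\begin{proof}[Proof of (4)]
Take $q=6$, $p=2$, $a=(1,5,1,5,1,5)$, and
\[f=f_0-x_0^2\,(t_1x_1^4+t_2x_3^4+t_3x_5^4).\]
On each coordinate axis of the base, $f$ is a sum of three binary forms, for some pairing of the even with the odd indices. These forms split into linear factors by Hensel's lemma. So all planes of that pairing deform along the axis, and $\widetilde\xi$ stays in $F^2$ there. Hence $\fa_1$ lies in the intersection of the ideals of the axes, which is $I$.

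Now pull back along $t_i\mapsto t$, so that $g=x_0^2(x_1^4+x_3^4+x_5^4)$, and take $b=(1,\dots,1)$ in (\ref{period}). Exactly one monomial of $g^3$ contributes, namely $x_0^6x_1^4x_3^4x_5^4$. Thus $\fa_2\not\subseteq(t^4)$, and no class proportional to $z$ lifts modulo $t^2$. The map $A\to\overline{\bb Q}[t]/t^2$ kills $I+\m^2$, so none lifts to $\widehat K_0(X_I)$.
\end{proof}

The first example shows that the estimate $\fa_j\subseteq(t^{n+j-1})$ is attained for all $n\ge2$ and all $j$, in large enough dimension. The second shows that the bound in (2) is optimal for $d=4$ and $r=2$.

\section{Transcendental obstructions: proof of Theorem \ref{limits}}
Both parts use the following construction. Let $k\subseteq K$ be a subfield, let $B$ be smooth and projective over $K$, and let $\mathcal Z$ be smooth and projective over $k[[t]]$, with special fibre $Z$. Let $X$ be the product of the base changes of $B$ and $\mathcal Z$ to $K[[t]]$, so that $Y=B\times_kZ$. Write $\theta:H^b(Z,\Omega^a_{Z/k})\to H^{b+1}(Z,\Omega^{a-1}_{Z/k})$ for contraction with the Kodaira--Spencer class.

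\begin{lemma}\label{first}
If $z\in K_0(Y)$ lifts modulo $t^2$, then its Chern character in
\[H^*(Y,\Omega^*_{Y/k})=H^*(B,\Omega^*_{B/k})\otimes_kH^*(Z,\Omega^*_{Z/k})\]
is killed by $1\otimes\theta$.
\end{lemma}
\begin{proof}
Up to sign, $1\otimes\theta$ is the boundary map of $0\to dt\wedge\Omega^{p-1}_{Y/k}\to\Omega^p_{X_{(t^2)}/k}|_Y\to\Omega^p_{Y/k}\to0$. The Chern character of a lift of $z$ gives a preimage of $\ch_p(z)$ in the cohomology of the middle term.
\end{proof}

\begin{proof}[Proof of (1)]
Take $k=\bb Q$ and a transcendental $u\in K$. Let $B$ be the elliptic curve $(u^3-u)y^2=x^3-x$, with origin $O$ and point $P=(u,1)$. Over $K'=K(\sqrt{u^3-u})$ it becomes the constant curve $E:y^2=x^3-x$, and $P^*(dx/y)\ne0$ in $\Omega^1_{K'}$. Pulling back the class of the diagonal of $E$ shows that $c_1(\cO(P-O))$ has a non-zero component in $H^1(E,\cO_E)\otimes\Omega^1_{K'}$. So this class is non-zero in $H^1(B,\Omega^1_{B/\bb Q})$, although its de Rham class over $K$ vanishes.

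Let $\mathcal Z=E\times E_t$, where $E_t$ is a deformation of $E$ with non-zero Kodaira--Spencer class. The diagonal $\Delta\subset Z$ satisfies $\theta[\Delta]\ne0$. The class $z=([\cO(P-O)]-1)\boxtimes[\cO(\Delta)]$ has zero Chern character in $H^*_\dR(Y/K)$. However, $1\otimes\theta$ sends its absolute $\ch_2$ to $c_1(\cO(P-O))\otimes\theta[\Delta]\neq0$.
\end{proof}

The proof of (2) borrows C.~Voisin's method of spreading out cycles on generic complete intersections \cite{Vo2} (Step 3), and contains an elementary instance of M.~Nori's connectivity theorem \cite{No} (Step 2).

\begin{proof}[Proof of (2)]
Let $M$ be connected of dimension $n+1$, with hyperplane class $\lambda$. We may assume $n\ge2$. We shall find an algebraic correspondence $\Gamma$ on $M$ with
\begin{equation}\Gamma(\lambda v)=v\qquad\text{for all }v\in H^q(M),\ q<n.\label{goal}\end{equation}
Composing $\Gamma$ with the Gysin map of any smooth hyperplane section then gives the required inverse.

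Descend $M$ to a countable algebraically closed field $k_0\subset\bb C$, and put $V_a=H^0(M,\cO(a))$. For $a\gg0$, let $(f,h)$ be the generic point of $V_a\times V_a$, with residue field $k$. Let $\mathcal Z$ be the hypersurface $f+th=0$, with special fibre $i:Z\hookrightarrow M_k$. For $b\gg a$, let $g$ be the generic point of $V_b\otimes k$, with residue field $K$, and let $B\subset Z_K$ be its zero locus. Form $X$ and $Y$ as above, and fix a $k_0$-embedding $K\subset\bb C$. Let $\gamma\in CH^n(Y)$ be the graph of $j:B\to Z$.

\smallskip
\emph{Step 1: the flat lift of $[\gamma]$ lies in $F^n$.} Work in de Rham cohomology over $K$. By the Lefschetz theorems, $\ker i_*$ is the vanishing cohomology, which lies in $H^n(Z)$ and is killed by $\lambda$. We have $j_*j^*=b\lambda$, and $j_*$ is injective on $H^n(B)$ because $n>\dim B$. So $j^*$ kills $\ker i_*$. By duality, $[\gamma]\in H^*(B)\otimes i^*H^*(M)$. By strictness of the Hodge filtration, $[\gamma]$ is the restriction of a class in $F^nH^{2n}_\dR(B\times M)$. The pullback of that class to $X$ is flat and lies in $F^n$.

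\smallskip
\emph{Step 2: $1\otimes\theta$ does not kill the class of $\gamma$ in $H^n(Y,\Omega^n_{Y/k})$.} This class is $(j^*\otimes1)[\Delta_Z]$, and the component of $[\Delta_Z]$ in $H^{n-1}(Z,\Omega^1_{Z/k})\otimes H^1(Z,\Omega_{Z/k}^{n-1})$ is a non-degenerate tensor. So it suffices to show that $\theta$ is non-zero on $H^1(Z,\Omega_{Z/k}^{n-1})$, and that
\begin{equation}j^*:H^{n-1}(Z,\Omega^1_{Z/k})\longrightarrow H^{n-1}(B,\Omega^1_{B/k})\label{inj}\end{equation}
is injective.

Suppose that $\theta$ vanishes on $H^1(Z,\Omega_{Z/k}^{n-1})$. As $(f,h)$ is the generic tangent vector of $V_a$, the subbundle $F^{n-1}$ of the vanishing cohomology of the smooth hypersurfaces of degree $a$ is then flat. For $a\gg0$ the vanishing cohomology has non-zero parts of types $(n,0)$ and $(0,n)$, so this subbundle is non-zero and proper. This contradicts the absolute irreducibility of the monodromy, which follows from the Picard--Lefschetz formula \cite[Ch.~3]{Vo1}.

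For (\ref{inj}), use the conormal sequence of $B$ in $Z\times_k\operatorname{Spec}K$:
\[0\to\cO_B(-b)\to\Omega^1_{Z/k}|_B\oplus(V_b^\vee\otimes\cO_B)\to\Omega^1_{B/k}\to0.\]
If $j^*v=0$, then $(v|_B,0)$ is the image of some $w\in H^{n-1}(B,\cO_B(-b))$. The map $H^{n-1}(B,\cO_B(-b))\to V_b^\vee\otimes H^{n-1}(B,\cO_B)$ is Serre dual to the multiplication
\[V_b\otimes H^0(B,\omega_B)\to H^0(B,\omega_B(b)).\]
This is surjective for $b\gg0$, because $V_b\otimes H^0(Z,\omega_Z(b))\to H^0(Z,\omega_Z(2b))$ is surjective and $H^1(Z,\omega_Z(b))=0$. Hence $w=0$ and $v|_B=0$. Finally $H^{n-1}(Z,\Omega^1_{Z/k}(-b))=0$ for $b\gg0$, so $v=0$.

\smallskip
\emph{Step 3: $CH^n(Y)$ is generated by $\gamma$ and by pullbacks from $M\times M$.} The variety $Y$ is the generic fibre, over $V_a\times V_a\times V_b$, of
\[\mathcal Y=\{(x,y,f,h,g):f(x)=g(x)=f(y)=0\}.\]
Over the complement of the diagonal, $\mathcal Y\to M\times M$ is a vector bundle. By homotopy invariance and localisation, $CH^n(M\times M)\to CH^n(Y\setminus\gamma)$ is surjective. Since $\gamma$ is irreducible of codimension $n$, localisation on $Y$ gives the claim.

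\smallskip
\emph{Step 4.} By Step 1 and our hypothesis, some $z'\in K_0(Y_{\bb C})$ lifts modulo $t^2$ and has de Rham Chern character $N[\gamma]$, with $N\ge1$. Spread the lift out over a finitely generated $K$-subalgebra of $\bb C$, specialise at a closed point, and push forward. After changing $N$, we obtain such a $z'$ over $K$.

By Step 3, $\ch_n(z')=c\gamma+\Gamma_0|_Y$ in $CH^n(Y)_{\bb Q}$, for some $c\in\bb Q$ and $\Gamma_0\in CH^n(M\times M)_{\bb Q}$. The map $Y\to M\times M$ extends to $X$. So Lemma \ref{first} shows that $1\otimes\theta$ kills the class of $\Gamma_0|_Y$, as well as that of $\ch_n(z')$. Step 2 forces $c=0$. Therefore $N[\gamma]=[\Gamma_0|_Y]$ in de Rham cohomology, and so in the singular cohomology of $Y_{\bb C}$. As correspondences, this reads $Nj^*=(ij)^*\,\Gamma_0\,i_*$. Composing with $i^*$ gives
\[N(ij)^*v=(ij)^*\Gamma_0(a\lambda v)\qquad(v\in H^*(M)).\]
The map $(ij)^*$ is injective in degrees at most $\dim B=n-1$. So $\Gamma=(a/N)\Gamma_0$ satisfies (\ref{goal}).
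\end{proof}

\end{document}
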